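# Arnold's transversality hypothesis for symmetric membranes and invariant metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arnold conjectured in 1972 that in a generic family of membranes, with or without symmetry, eigenvalues collide exactly as they do in a generic family of equivariant symmetric matrices. We prove this for every dimension $n\ge2$, every finite symmetry group and every number of parameters, with Dirichlet or Neumann conditions. We also prove it for invariant metrics on a closed manifold, when a compact Lie group acts with a free orbit of codimension at least two.

## 1. Introduction

### 1.1 The theorem

Let a compact Lie group $G$ act smoothly on a compact connected manifold $M$ of dimension $n\ge 2$. We consider three settings.

- **(Dir), (Neu).** $M$ is the closure of a smooth bounded domain in $\mathbb R^n$, invariant under a finite group $G\subset O(n)$. The parameter space $\mathcal X$ consists of the smooth equivariant embeddings $x:M\to\mathbb R^n$, and $g_x$ is the pullback of the Euclidean metric. We impose Dirichlet or Neumann conditions respectively.
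- **(Riem).** $M$ is closed, some point has trivial stabilizer, and $n-\dim G\ge2$. The space $\mathcal X$ consists of the smooth invariant metrics, and $g_x=x$. This includes every effective action of a finite group.

In each case $\mathcal X$ is open in a separable Fréchet space $\mathcal F$. The *eigenvalues of $x$* are those of $-\Delta_{g_x}$. The eigenvalue $0$ is simple when it occurs, and we ignore it.

For a real orthogonal representation $E$, let $S(E)$ be the space of equivariant symmetric endomorphisms and $S_0(E)$ its trace-free part. Write $E\cong\bigoplus V_i^{m_i}$ with the $V_i$ irreducible and pairwise non-isomorphic. Each $\mathbb K_i=\operatorname{End}_G(V_i)$ is $\mathbb R$, $\mathbb C$ or $\mathbb H$, and $S(E)$ is the sum of the spaces of Hermitian $m_i\times m_i$ matrices over the $\mathbb K_i$. Hence
$$
c(E):=\dim S_0(E)=\sum_i\Big(m_i+\binom{m_i}{2}\dim_{\mathbb R}\mathbb K_i\Big)-1 .
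$$
In particular, $c(E)=0$ exactly when $E$ is irreducible.

Let $\lambda_1,\dots,\lambda_r$ be distinct eigenvalues of $x$, with real eigenspaces $E_j$. A direction $h\in\mathcal F$ determines $\dot A_j(h)\in S(E_j)$ by
$$
\langle \dot A_j(h)u,v\rangle=\frac{d}{ds}\Big|_{s=0}\int_M\big(\langle du,dv\rangle_{g_{x+sh}}-\lambda_juv\big)\,d\mathrm{vol}_{g_{x+sh}}. \tag{1}
$$
Taking trace-free parts gives the *splitting map* $\mathcal F\to\bigoplus_j S_0(E_j)$. A family is transverse to the multiplicity strata when the splitting maps are onto on its tangent spaces.

**Theorem.** *In each of the three settings, let $P$ be a manifold of dimension $k\ge0$, and give $C^\infty(P,\mathcal X)$ the compact-open $C^\infty$ topology. A residual set of families $F\in C^\infty(P,\mathcal X)$ has the following property. For every $t\in P$ and all distinct eigenvalues $\lambda_1,\dots,\lambda_r$ of $F(t)$, the splitting map composed with $dF_t$ maps $T_tP$ onto $\bigoplus_jS_0(E_j)$. Consequently:*

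1. *At every $t$ we have $\sum_\lambda c(E_\lambda)\le k$, the sum running over the whole spectrum.*
2. *Near $t$, the parameters at which none of the $\lambda_j$ splits form a submanifold of codimension exactly $c=\sum_j c(E_j)$.*
3. *There are coordinates $(B_1,\dots,B_r,t')\in\bigoplus_j S_0(E_j)\times\mathbb R^{k-c}$ centred at $t$, and smooth functions $\mu_j$, such that the eigenvalues near $\lambda_j$ are those of $\mu_jI+B_j$.*

**Corollary.** *For a generic $x\in\mathcal X$, every real eigenspace is irreducible. In a generic one-parameter family, the only collisions are between two non-isomorphic irreducible representations. A collision of two isomorphic ones requires $2$, $3$ or $5$ parameters for real, complex or quaternionic type respectively.*

### 1.2 Previous results and what is new

The hypothesis is due to Arnold [A]. Its pointwise version, that the splitting map is onto at *every* $x$, is false; see Colin de Verdière [C] and Section 6. The theorem is the version for generic families. The best earlier results known to me are as follows.

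*Membranes.* For trivial $G$, generic simplicity is due to Micheletti [Mi] and Uhlenbeck [U], and the one-parameter non-crossing rule to Teytel [T]. With finite symmetry, generic irreducibility ($k=0$) was known for groups whose irreducible representations have dimension at most two. This is due to Pereira [P] for Dirichlet conditions and to Marrocos and Pereira [MP] for Neumann conditions. The latter also treat each isotypic component separately for any finite group, and they state the general case as their Conjecture 1.

*Metrics.* For trivial $G$, Greilhuber and Kepplinger [GK] proved the hypothesis for one eigenvalue at a time and all $k$. With symmetry, the case $k=0$ is Yau's Problem 42 [Y]. After work of Zelditch [Z], Morozov and Shelukhin [MS] recently settled it for all finite groups. Cianci, Judge, Lin and Sutton [CJLS] settled it for free torus actions. A preprint of Brito and Marrocos [BM] states it for principal bundles with totally geodesic fibres.

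The following parts of the theorem are new.

- **Membranes, for all $k$ and all finite $G$.** The statement for general $k$ is new even without symmetry. The case $k=0$ proves the Marrocos–Pereira conjecture and its Dirichlet analogue for all finite groups, including the symmetry groups of the Platonic solids.
- **Invariant metrics, for all $k$.** This contains the Laplace–Beltrami theorem of [MS] and the non-crossing rule of [GK] for the space of all metrics. It also covers simultaneous degeneracies of several eigenvalues, and positive-dimensional groups acting with singular orbits.

### 1.3 Method

We follow the scheme that Nijholt and Rink [NR] use for generic $k$-parameter bifurcations with symmetry. One reduces equivariant endomorphisms to matrices over $\mathbb R,\mathbb C,\mathbb H$ while keeping track of the spectrum, counts codimensions there, and pulls the count back through a submersion. In their problem every equivariant perturbation of the linearization is allowed, which supplies the submersion. Here we must show that the submersion property fails only on a set that generic families avoid.

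We do this by showing that a further derivative has infinite rank. Arguments of that kind appear in Henry [H], who also uses rapidly oscillating boundary perturbations, and in [GK]. Related rank arguments on jets appear in Wendl [W] and [MS]. Our main device is to test a relation among eigenfunctions at two points on the same level set of the oscillating phase. This gives an elementary equation for the leading Taylor polynomial of the relation.

## 2. Reduction to matrices

### 2.1 Charts

Fix $x_0\in\mathcal X$ and distinct eigenvalues $\lambda_1,\dots,\lambda_r$, with eigenspaces $E_j$. There are disjoint open intervals $I_j\subset(0,\infty)$ around the $\lambda_j$, a neighbourhood $U$ of $x_0$, and smooth maps
$$
J_j:U\to \operatorname{Hom}_G(E_j,C^\infty(M)),\qquad A_j:U\to S(E_j)
$$
with two properties. The map $J_j(x)$ is an $L^2(g_x)$-isometry onto the spectral subspace of $I_j$, and
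$$
-\Delta_{g_x}J_j(x)=J_j(x)A_j(x). \tag{2}
$$

To construct them, let $\Pi$ be the restriction to $E_j$ of the Riesz projection at $x$, and put $J_j=\Pi(\Pi^*\Pi)^{-1/2}$. By elliptic regularity, the resolvent on each Sobolev space depends smoothly on $x$ in a sufficiently high $C^s$ norm. This is the sense in which our maps on $U$ are smooth.

We call these data a *chart*. Let $A^\circ:U\to\bigoplus S_0(E_j)$ be the trace-free part of $(A_j)$, and put $Z=(A^\circ)^{-1}(0)$. At $x\in Z$ every $A_j(x)$ is scalar. Differentiating the weak form of (2) shows that $dA^\circ(x)$ is then the splitting map, under the identifications $J_j(x)$.

### 2.2 Kernels and exceptional points

Let $\Sigma=M$ in (Riem) and $\Sigma=\partial M$ otherwise. Put $d=\dim\Sigma$, and write $g$ for the metric that $g_x$ induces on $\Sigma$.

Call a point of $\Sigma$ *free* if its stabilizer is trivial. Free points form a dense open set. In (Riem) this is the principal orbit theorem. For membranes, an element of $G$ fixing an open subset of $\Sigma$ fixes a tangent hyperplane and the outward normal $\nu$, so it is the identity.

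Choose an orthonormal basis of each $E_j$, and let $u_\alpha$ run over the images of these bases under the $J_j(x)$. Define functions on $\Sigma$ by
$$
\varphi_\alpha=u_\alpha\ \ \text{(Riem)},\qquad \varphi_\alpha=\partial_\nu u_\alpha\ \ \text{(Dir)},\qquad \varphi_\alpha=u_\alpha|_\Sigma\ \ \text{(Neu)}.
$$
View $b\in Y:=\bigoplus S(E_j)$ as a block diagonal symmetric matrix, and set
$$
K_b(y,y')=\sum b_{\alpha\beta}\varphi_\alpha(y)\varphi_\beta(y'),\qquad
\rho_b(y)=K_b(y,y),\qquad
Q_b=\sum b_{\alpha\beta}\,d\varphi_\alpha\otimes d\varphi_\beta .
$$
These are $G$-invariant because $b$ commutes with $G$. Put $\lambda_j(x)=\operatorname{tr}A_j(x)/\dim E_j$, and write $\lambda b=(\lambda_j(x)b_j)_j$.

The *test maps* are the following countably many smooth maps from $U\times Y$ to spaces of sections over $\Sigma$:

- $\Phi_N(x,b)$, for $N\ge1$, is the $(N-1)$-jet of $K_b$ along the diagonal;
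- $\Psi(x,b)$ is the trace-free part of $Q_b$;
- $\Theta(x,b)=\operatorname{tr}Q_b-\rho_{\lambda b}$.

Call $x\in U$ *exceptional* if some test map vanishes at some $(x,b)$ and its partial derivative in $x$ has infinite rank there.

**Proposition.** *If $x\in Z$ is not exceptional, then $dA^\circ(x)$ is onto.*

Sections 3–5 prove the Proposition. We first deduce the theorem from it.

### 2.3 Proof of the theorem

**Lemma 1.** *Let $Y$ be a finite-dimensional vector space, $O\subset\mathcal X\times Y$ an open set, and $\theta:O\to\mathbb R^\ell$ a smooth map with $\partial_x\theta$ everywhere onto. For a residual set of $F$, zero is a regular value of $(t,b)\mapsto\theta(F(t),b)$ on its domain.*

*Proof.* By the Lindelöf property, $O$ is a countable union of sets $C$ with these properties: $C$ is closed in $\mathcal X\times Y$, its projection to $Y$ is bounded, and on a neighbourhood $O'$ of $C$ the derivative $\partial_x\theta$ is already onto on a fixed finite-dimensional subspace $V\subset\mathcal F$.

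Fix such a $C$ and a compact set $L\subset P$. Consider the families $F$ for which every zero $(t,b)$ with $t\in L$ and $(F(t),b)\in C$ is regular. They form an open set, by compactness.

For density, replace $F$ by $F+\chi v$, where $v\in V$ is small and $\chi\in C_c^\infty(P)$ equals $1$ near $L$. The map $(t,b,v)\mapsto\theta(F(t)+v,b)$ is a submersion wherever $(F(t)+v,b)\in O'$. The parametric Sard theorem shows that almost every small $v$ works.

Now intersect over all $C$ and a compact exhaustion of $P$. ∎

Fix a chart. We claim that a generic family avoids its exceptional points. Suppose a test map vanishes at $(x,b)$ and has $x$-derivative of infinite rank there. Let $\ell=k+\dim Y+1$. Composing the test map with $\ell$ suitable scalar point evaluations gives a map $\theta$ with $\partial_x\theta$ onto in a neighbourhood $O$ of $(x,b)$. Since $\ell>\dim(P\times Y)$, Lemma 1 says that for generic $F$ the map $\theta(F(t),b)$ has no zeros. Countably many such $O$ cover all such pairs $(x,b)$ for each test map. This proves the claim.

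Next apply Lemma 1, with no variable $b$, to $A^\circ$ on the open set where $dA^\circ$ is onto. Together with the claim and the Proposition, this shows that zero is a regular value of $A^\circ\circ F$ for generic $F$.

Countably many charts suffice. Indeed, fix $r$ and the multiplicities $\dim E_j$. The tuples $(x,\lambda_1,\dots,\lambda_r)$ with these multiplicities form a separable metric space. It is covered by countably many sets $U\times\prod I_j$ from charts centred at such tuples. If a tuple lies in one of these sets, then $x\in Z$, because the multiplicities agree.

This proves the surjectivity statement. Item 1 follows by counting dimensions. Items 2 and 3 follow from the submersion theorem for $A^\circ\circ F$, with $\mu_j=\lambda_j\circ F$. ∎

## 3. Two lemmas on kernels

From now on, fix a non-exceptional $x\in Z$. Each $u_\alpha$ is then an eigenfunction. Suppose, for a contradiction, that $dA^\circ(x)$ is not onto, and choose
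$$
0\ne a\in\bigoplus S_0(E_j)\quad\text{orthogonal to the image of }dA^\circ(x). \tag{3}
$$

Say that $K_b$ has *order at least $N$* if its derivatives of order less than $N$ vanish on the whole diagonal. In local coordinates we then have
$$
K_b(y,y+z)=p_y(z)+O(|z|^{N+1}),
$$
where $p_y$ is a well-defined homogeneous polynomial of degree $N$ on $T_y\Sigma$. If the order is exactly $N$, then $p_y\ne0$ on a nonempty open set, and hence at some free point.

Differentiating $\rho_b=0$ twice gives
$$
\rho_b=0\quad\Longrightarrow\quad \sum b_{\alpha\beta}\varphi_\alpha\,\partial_i\varphi_\beta=0,\qquad \sum b_{\alpha\beta}\varphi_\alpha\,\partial_i\partial_j\varphi_\beta=-(Q_b)_{ij}. \tag{4}
$$
Thus $\rho_b=0$ implies order at least $2$. If also $Q_b=0$, the order is at least $3$.

**Lemma 2.** *Let $b\neq0$. In (Dir) and (Neu), assume that $b$ has only one nonzero block. Then $K_b$ has finite order.*

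*Proof.* Let $\varphi=(\varphi_1,\dots,\varphi_m)$ list the functions belonging to the nonzero blocks. They are linearly independent on every nonempty open subset of $\Sigma$. In (Riem), separate the eigenvalues by applying polynomials in $\Delta$, and use unique continuation. For membranes, use the fact that an eigenfunction with zero Cauchy data on an open part of the boundary vanishes.

In a coordinate chart, let $W_y\subset\mathbb R^m$ be the span of all derivatives $\partial^\gamma\varphi(y)$, $|\gamma|\ge0$. Near a point where $\dim W_y$ is maximal, finitely many of these derivatives form a basis of $W_y$, and their derivatives again lie in $W_y$. So $W_y$ is a constant subspace there. It contains the values of $\varphi$, so it equals $\mathbb R^m$.

If all derivatives of $K_b$ vanished on the diagonal, the bilinear form $b$ would vanish on $W_y\times W_y$. This would give $b=0$. ∎

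Write $\delta$ for differentiation in $x$ in a given direction, extended complex-linearly. A *probe* at a free point $y_0$ consists of local coordinates, a constant covector $\xi\ne0$, and directions in $\mathcal F\otimes\mathbb C$ depending on $\tau\to+\infty$, such that near $y_0$
$$
\delta\varphi_\alpha\equiv e^{i\tau\xi\cdot y}\sum_{w\ge-1}\tau^{-w}C_w\varphi_\alpha . \tag{5}
$$
The $C_w$ are differential operators, which may depend on the eigenvalue of $u_\alpha$. The sign $\equiv$ denotes an asymptotic expansion, valid with all derivatives, modulo a $\tau$-dependent linear combination of the $\varphi_\beta$.

In the derivative of a test map, these linear combinations contribute only terms in a fixed finite-dimensional space. Part (a) below allows us to ignore such terms.

**Lemma 3.**

(a) *Let $f_\tau$ lie in a fixed finite-dimensional space of continuous vector-valued functions near $y_0$. If $\tau^{-s}e^{-i\tau\xi\cdot y}f_\tau\to f$ locally uniformly, then $f=0$.*

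(b) *If $\rho_b=0$, then for every probe and every $w$ we have $\sum b_{\alpha\beta}\,\varphi_\alpha\,C_w\varphi_\beta=0$ near $y_0$.*

(c) *Let $K_b$ have order $N\ge2$. Suppose that for some probe and some $w$, the operator $C_w$ is the same for all nonzero blocks of $b$ and has the form $L^{ij}\partial_i\partial_j+\text{lower order terms}$. Then*
$$
L^{ij}(y_0)\,\partial_i\partial_jp_{y_0}(z)=0\qquad\text{whenever }\xi\cdot z=0 .
$$

*Proof.* (a) By the Riemann–Lebesgue lemma, $\tau^{-s}f_\tau\to0$ as distributions. In a finite-dimensional space this implies locally uniform convergence. Hence $|f|=0$.

(b), (c) Let $K_b$ have order at least $N$. Fix $0\le l<N$ and a constant vector $z$ with $\xi\cdot z=0$. Since $\Phi_N(x,b)=0$ and $x$ is not exceptional, the functions
$$
f_\tau(y)=\partial_s^l\big|_{s=0}\,\delta K_b(y,y+sz)
$$
lie in a fixed finite-dimensional space.

The phase in (5) takes the same value at $y$ and at $y+sz$. So, modulo another fixed finite-dimensional space,
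$$
f_\tau(y)\sim e^{i\tau\xi\cdot y}\sum_w\tau^{-w}\,\partial_s^l\big|_{s=0}\big[(C_w\otimes1+1\otimes C_w)K_b\big](y,y+sz).
$$
By (a) and induction on $w$, every coefficient vanishes. Taking $N=1$ and $l=0$ gives (b).

In the situation of (c), the bracket equals $2s^{N-2}L^{ij}(y)\,\partial_i\partial_jp_y(z)+O(s^{N-1})$. Taking $l=N-2$ gives (c). ∎

## 4. Proof of the Proposition for metrics

Formula (1) gives
$$
\sum_j\operatorname{tr}\big(a_j\dot A_j(h)\big)=-\int_M\Big\langle h,\;Q_a-\tfrac12(\operatorname{tr}Q_a-\rho_{\lambda a})\,g\Big\rangle .
$$
The tensor paired with $h$ is invariant, so it is itself an admissible $h$. By (3) it vanishes. Hence there is a function $f$ with
$$
Q_a=fg,\qquad \rho_{\lambda a}=(n-2)f. \tag{6}
$$

Let $u=u_\alpha$ have eigenvalue $\lambda$. Differentiating (2) gives
$$
(\Delta+\lambda)\,\delta u=\operatorname{div}(h\nabla u)-\tfrac12\langle d\operatorname{tr}h,du\rangle\quad\text{modulo }\ker(\Delta+\lambda). \tag{7}
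$$
We shall choose $h$ so that the right side is $e^{i\tau\psi}$ times a fixed function supported where $d\psi\ne0$. The identity
$$
e^{-i\tau\psi}(\Delta+\lambda)e^{i\tau\psi}=-\tau^2|d\psi|^2+i\tau(2\nabla\psi\cdot\nabla+\Delta\psi)+\Delta+\lambda \tag{8}
$$
then determines recursively a formal solution $e^{i\tau\psi}\sum_{w\ge2}\tau^{-w}C_wu$. Since $\Delta+\lambda$ is invertible modulo its kernel on every Sobolev space, this formal solution is an expansion of the form (5).

### 4.1 Dimension $n\ge3$

**The probes.** Let $y_0$ be free, and let $\xi\ne0$ annihilate the tangent space of its orbit. Let $H_0$ be any trace-free symmetric tensor on $\ker\xi\subset T_{y_0}M$, extended by zero in the orthogonal direction.

The orbit has an invariant tubular neighbourhood $G\times S$, where $S$ is a small slice. On it choose an invariant function $\psi$ without critical points and with $d\psi(y_0)=\xi$. Choose coordinates near $y_0$ in which $\psi=\xi\cdot y$.

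Extend $H_0$ to an invariant symmetric tensor $H$, compactly supported in the tube, with
$$
\operatorname{tr}H=0,\qquad H\nabla\psi=0 .
$$
This is possible because the action on the tube is free: choose $H$ along $S$ and translate it by $G$.

Take $h=e^{i\tau\psi}H$. The right side of (7) is $e^{i\tau\psi}\operatorname{div}(H\nabla u)$. By (8),
$$
C_w=0\quad(w<2),\qquad C_2=-|d\psi|^{-2}\operatorname{div}(H\nabla\,\cdot\,). \tag{9}
$$
The operator $C_2$ does not depend on the eigenvalue.

**Step 1: $K_a$ has order at least $3$.** By (6), $\Psi(x,a)=0$, so $\partial_x\Psi(x,a)$ has finite rank. We compute it modulo a fixed finite-dimensional space. By (9), $\delta Q_a=O(\tau^{-1})$. Also $\langle h,Q_a\rangle=f\operatorname{tr}h=0$. Therefore
$$
\delta\Big(Q_a-\tfrac1n(\operatorname{tr}_gQ_a)\,g\Big)=-f\,e^{i\tau\psi}H+O(\tau^{-1}).
$$
Lemma 3(a) gives $f(y_0)H_0=0$. Since $\dim\ker\xi\ge2$, we may take $H_0\ne0$. So $f=0$ at free points, and hence everywhere.

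Now $Q_a=0$ and $\rho_{\lambda a}=0$, so $\Delta\rho_a=2\operatorname{tr}Q_a-2\rho_{\lambda a}=0$. Moreover $\int_M\rho_a=\sum_j\operatorname{tr}a_j=0$. Thus $\rho_a=0$. By (4) and Lemma 2, $K_a$ has finite order $N\ge3$.

**Step 2: the leading polynomial vanishes.** Choose a free point $y_0$ and a vector $z_0$ with $p_{y_0}(z_0)\neq0$. The orbit has codimension at least two, so some $\xi\ne0$ annihilates both its tangent space and $z_0$. Let $q$ be the restriction of $p_{y_0}$ to $\ker\xi$.

By Lemma 3(c) and (9), the Hessian of $q$ is everywhere orthogonal to every trace-free $H_0$. In orthonormal coordinates on $\ker\xi$, this means that $\partial_i\partial_jq=q_1\delta_{ij}$ for some polynomial $q_1$. Given $l$, choose $i\ne l$. Then
$$
\partial_lq_1=\partial_l\partial_i\partial_iq=\partial_i(\partial_i\partial_lq)=0 .
$$
So all third derivatives of $q$ vanish. Since $q$ is homogeneous of degree $N\ge3$, we get $q=0$. This contradicts $q(z_0)\ne0$.

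### 4.2 Dimension $n=2$

Here $G$ is finite. By (6), $b=\lambda a$ is nonzero and satisfies $\rho_b=0$. By Lemma 2, the kernel $K_{\lambda b}$ has a finite order $N\ge0$. Choose a free point $y_0$ at which its leading polynomial $p$ is nonzero.

Take isothermal coordinates $g=\omega|dy|^2$ near $y_0$, a Euclidean unit vector $\xi$, and a cutoff $\chi$ of small support with $\chi=1$ near $y_0$. Let $h$ be the sum of the $G$-translates of $\chi\omega^{-1}e^{i\tau\xi\cdot y}g$.

Near $y_0$ the right side of (7) is $-\lambda\omega^{-1}e^{i\tau\xi\cdot y}u$. For any differential operator $B$ we have $(\Delta+\lambda)Bu=[\Delta,B]u$. Hence (8) gives $C_wu=\lambda B_wu$, where
$$
B_1=0,\qquad B_2=1,\qquad B_{w+1}=2i(\xi\cdot\partial)B_w+\omega[\Delta,B_{w-1}].
$$
These operators do not depend on $\lambda$. By induction, $B_w=(2i\xi\cdot\partial)^{w-2}+\text{lower order terms}$. Lemma 3(b) with $w=N+2$ gives
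$$
0=\big[(1\otimes B_{N+2})K_{\lambda b}\big](y_0,y_0)=(2i)^NN!\,p(\xi).
$$
This holds for every unit $\xi$, so $p=0$, a contradiction. The Proposition is proved in (Riem). ∎

## 5. Proof of the Proposition for membranes

Identify $M$ with $x(M)$. Every smooth invariant function $h$ on $\Sigma$ arises from an equivariant vector field $X$ with $X=h\nu$ on $\Sigma$. We use these directions.

Hadamard's formulas [H] express (1) as
$$
-\int_\Sigma h\,\partial_\nu u\,\partial_\nu v\quad\text{(Dir)},\qquad 
\int_\Sigma h\,\big(\langle\nabla_\Sigma u,\nabla_\Sigma v\rangle-\lambda uv\big)\quad\text{(Neu)}.
$$
By (3) and invariance,
$$
\rho_a=0\quad\text{(Dir)},\qquad \operatorname{tr}Q_a-\rho_{\lambda a}=0\quad\text{(Neu)}. \tag{10}
$$

### 5.1 The probes

We use the standard pseudodifferential description of the Dirichlet-to-Neumann map ([LU]; see also [LS] for surfaces). For each real $\lambda$ there is an extension operator $\mathcal P_\lambda:C^\infty(\Sigma)\to C^\infty(M)$ such that $(\Delta+\lambda)\mathcal P_\lambda$ is smoothing and $\Lambda_\lambda=\partial_\nu\mathcal P_\lambda$ is a classical pseudodifferential operator of order one. It has the following properties.

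- **(L1)** Its principal symbol is $|\xi|$. The difference $\Lambda_\lambda-\Lambda_0$ has order $-1$ and principal symbol $-\lambda/(2|\xi|)$.
- **(L2)** If $d=1$, the full symbol of $\Lambda_0$ in an arclength coordinate is $|\xi|$.

Both can be read off from the factorization in [LU]. Write $\Delta=\partial_r^2+m\,\partial_r+\Delta_r$, where $r$ is the distance to $\Sigma$. Modulo smoothing operators, $\Lambda_\lambda=R(0)$, where
$$
R^2-\partial_rR-mR+\Delta_r+\lambda=0 .
$$
Solving for the symbol term by term gives (L1). If $d=1$, the arclength operator $|{-i\partial}|$ on each parallel curve solves this equation for $\lambda=0$, which gives (L2).

Let $u=u_\alpha$ have eigenvalue $\lambda$, and put $\varphi=\varphi_\alpha$. By (2), the shape derivative $u'=\delta u-X\cdot\nabla u$ has $(\Delta+\lambda)u'$ in the eigenspace. On $\Sigma$ we have $\Delta=\partial_\nu^2+\kappa\,\partial_\nu+\Delta_\Sigma$, where $\kappa$ is the sum of the principal curvatures, and $\delta\nu=-\nabla_\Sigma h$. Differentiating the boundary condition and the definition of $\varphi$ gives, on $\Sigma$,
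$$
\begin{aligned}
u'&=-h\varphi, & \delta\varphi&=\partial_\nu u'-\kappa h\varphi &&\text{(Dir)},\\
\partial_\nu u'&=\operatorname{div}_\Sigma(h\nabla_\Sigma\varphi)+\lambda h\varphi, & \delta\varphi&=u' &&\text{(Neu)}.
\end{aligned}
$$

Near a free point $y_0$, take any coordinates, any $\xi\ne0$, and a cutoff $\chi$ of small support with $\chi=1$ near $y_0$. Let $h$ be the sum of the $G$-translates of $\chi e^{i\tau\xi\cdot y}$. Write $\Lambda_\lambda^{-1}$ for a parametrix of $\Lambda_\lambda$. Then
$$
\delta\varphi\equiv-\Lambda_\lambda(h\varphi)-\kappa h\varphi\ \ \text{(Dir)},\qquad
\delta\varphi\equiv\Lambda_\lambda^{-1}\big(\operatorname{div}_\Sigma(h\nabla_\Sigma\varphi)+\lambda h\varphi\big)\ \ \text{(Neu)}. \tag{11}
$$

To justify this, consider $v=u'+\mathcal P_\lambda(h\varphi)$ in (Dir) and $v=u'-\mathcal P_\lambda\Lambda_\lambda^{-1}\partial_\nu u'$ in (Neu). Smoothing operators send our oscillating data to $O(\tau^{-\infty})$. So, up to such errors, $v$ satisfies the homogeneous boundary condition and $(\Delta+\lambda)v$ lies in the eigenspace. By the Fredholm alternative and elliptic estimates, $v$ is within $O(\tau^{-\infty})$ of the eigenspace.

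For an operator with symbol $\sigma$ we have the expansion
$$
e^{-i\tau\xi\cdot y}\operatorname{Op}(\sigma)\big(e^{i\tau\xi\cdot y}\varphi\big)\sim\sum_\gamma\frac1{\gamma!}(\partial_\xi^\gamma\sigma)(y,\tau\xi)\,(-i\partial)^\gamma\varphi . \tag{12}
$$
The other translates of the cutoff contribute $O(\tau^{-\infty})$ near $y_0$, by pseudolocality. Thus we have a probe.

Let $\eta=\xi^\sharp/|\xi|$ be the unit vector field dual to $\xi$. Then $\partial_{\xi_i}|\xi|=\eta^i$ and $\partial_{\xi_i}\partial_{\xi_j}|\xi|=(g^{ij}-\eta^i\eta^j)/|\xi|$. Near $y_0$, the Neumann datum in (11) is
$$
e^{i\tau\xi\cdot y}\big(i\tau|\xi|\,\eta\cdot\partial\varphi+\Delta_\Sigma\varphi+\lambda\varphi\big).
$$
Using (L1) and (12), we obtain
$$
\begin{aligned}
C_{-1}&=-|\xi|\ \text{ in (Dir)},\qquad C_{-1}=0\ \text{ in (Neu)},\\
C_0&=i\,\eta\cdot\partial+(\text{order }0),\\
C_1&=\varepsilon\,|\xi|^{-1}\big[(g^{ij}-\eta^i\eta^j)\partial_i\partial_j+\lambda\big]+(\text{order}\le1).
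\end{aligned} \tag{13}
$$
Here $\varepsilon=\frac12$ in (Dir) and $\varepsilon=1$ in (Neu). The unspecified terms do not depend on $\lambda$.

When $d=1$ we need all orders. Use arclength and take $\xi=1$. At positive frequencies $\zeta$, (L1) and (L2) give the symbols
$$
\Lambda_\lambda:\ \zeta-\frac{\lambda}{2\zeta}+O(\zeta^{-2}),\qquad
\Lambda_\lambda^{-1}:\ \frac1\zeta+O(\zeta^{-3}),\qquad
\Lambda_\lambda^{-1}\partial:\ i+\frac{i\lambda}{2\zeta^2}+O(\zeta^{-3}).
$$
Substituting into (11) and (12) gives, for every $N\ge2$,
$$
C_{N+1}=\varepsilon_N\,\lambda\,(i\partial)^N+(\text{order}<N), \tag{14}
$$
where $\varepsilon_N=\frac12$ in (Dir) and $\varepsilon_N=1+\frac N2$ in (Neu).

### 5.2 The contradiction

Derivatives of test maps are again computed modulo fixed finite-dimensional spaces. The variation of the metric on $\Sigma$ is $2h$ times the second fundamental form, so it is $O(1)$.

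**Step 1: there is $b\ne0$ with $\rho_b=0$.** In (Dir), take $b=a$.

In (Neu), equation (10) says that $\Theta(x,a)=0$. By (13),
$$
\delta\Theta=-2\tau\,|\xi|\,e^{i\tau\xi\cdot y}\,Q_a(\eta,\eta)+O(1).
$$
By Lemma 3(a), $Q_a(\eta,\eta)=0$ for every unit vector $\eta$ at every free point. Hence $Q_a=0$, and (10) gives $\rho_{\lambda a}=0$. Take $b=\lambda a$.

**Step 2: $\rho_b=0$ implies $\rho_{\lambda b}=0$.** Apply Lemma 3(b) with $w=1$. By (4) and (13),
$$
\rho_{\lambda b}=\operatorname{tr}Q_b-Q_b(\eta,\eta)
$$
for every unit vector $\eta$. This holds at free points, and by continuity everywhere. If $d=1$, the right side is zero.

If $d\ge2$, it follows that $Q_b=fg$ for some function $f$, and that $\rho_{\lambda b}=(d-1)f$. In particular $\Psi(x,b)=0$. From (5),
$$
d\,\delta\varphi=e^{i\tau\xi\cdot y}\Big[i\tau^2\,\xi\,C_{-1}\varphi+\tau\big(d(C_{-1}\varphi)+i\xi\,C_0\varphi\big)+O(1)\Big].
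$$
In $\delta Q_b$, the terms containing an undifferentiated $\varphi$ cancel by (4). What remains is
$$
\delta Q_b=2\tau f\,e^{i\tau\xi\cdot y}\Big(C_{-1}\,g-\frac{\xi\otimes\xi}{|\xi|}\Big)+O(1).
$$
Up to $O(1)$, the variation $\delta\Psi$ is the trace-free part of this tensor. Since $d\ge2$, the trace-free part of $\xi\otimes\xi$ is nonzero. Lemma 3(a) gives $f=0$, as required.

**Step 3: reduction to one eigenvalue.** By Step 2, $\rho_{\lambda^lb}=0$ for every $l\ge0$. The $\lambda_j$ are distinct, so polynomial interpolation shows that each block of $b$ separately satisfies $\rho=0$. Replace $b$ by one of its nonzero blocks.

By Lemma 2 and (4), $K_b$ has finite order $N\ge2$. Choose a free point $y_0$ with $p=p_{y_0}\ne0$.

**Step 4: the case $d=1$.** Lemma 3(b) with $w=N+1$, together with (14), gives $\varepsilon_N\lambda\, i^N\partial^Np=0$. Since $\lambda>0$, this forces $p=0$, a contradiction.

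**Step 5: the case $d\ge2$.** Use orthonormal coordinates on $T_{y_0}\Sigma$. Lemma 3(c) with $w=1$ gives
$$
(\Delta p-\partial_\eta^2p)(z)=0\qquad\text{for every unit vector }\eta\perp z .
$$
Fix $z\neq0$ and sum over an orthonormal basis of $z^\perp$. The second derivative of $p$ at $z$ in the radial direction is $N(N-1)p(z)/|z|^2$. The sum therefore yields the polynomial identity
$$
(d-2)\,|z|^2\Delta p+N(N-1)\,p=0 .
$$
For the positive definite Fischer product $[p,q]=(p(\partial)q)(0)$, multiplication by $|z|^2$ is adjoint to $\Delta$. Pairing the identity with $p$ gives
$$
(d-2)\,[\Delta p,\Delta p]+N(N-1)\,[p,p]=0 .
$$
Hence $p=0$, a contradiction. This completes the proof of the Proposition, and of the theorem. ∎

## 6. The hypotheses

**Exceptional membranes exist.** Take the unit ball in $\mathbb R^4$, with Dirichlet conditions and trivial $G$. Some eigenspace contains a copy of the 9-dimensional space of quadratic spherical harmonics. The 45 pairwise products of their normal derivatives lie in the 35-dimensional space of quartic forms on $S^3$. So they satisfy a nonzero trace-free relation, and the splitting map is not onto. The theorem therefore cannot hold for all families.

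**For membranes, finiteness of $G$ cannot simply be dropped.** Every smooth bounded domain invariant under $SU(2)\subset O(4)$ is a ball or a spherical shell. The quadratic spherical harmonics are reducible under $SU(2)$, so every such domain has a reducible eigenspace. Thus Conjecture 1 of [MP], which is stated for all compact subgroups of $O(n)$, is true for finite groups and false in general.

**For metrics, finite stabilizers do not suffice.** Let $D$ be the symmetry group of the square. Let $G=T^2\rtimes D$ act on the first factor of $T^2\times B$, where $B$ is any closed connected manifold. Every invariant metric is a warped product whose fibres are square tori. The Fourier modes $(5,0)$ and $(3,4)$ then have the same spectrum, although they lie in different $D$-orbits. So every invariant metric has reducible eigenspaces.

The theorem makes no claim about actions whose free orbits have codimension zero or one.
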